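# The singular integrals that characterize product and flag Hardy spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all finite systems of smooth homogeneous two-parameter singular integrals that characterize the product Hardy space $H^1(\mathbb R^n\times\mathbb R^m)$. We do the same for the flag Hardy space $H^1_F$ of Han and Lu. The criterion is a rank condition on the symbols. It is equivalent to the Fefferman–Stein decomposition of the dual $BMO$ space, and it also yields a characterization of $H^p$ for $p$ near $1$. This extends Uchiyama's theorem to two parameters, where the known characterizations come from iterating one-parameter results. The proof rests on the fact that, at most heights, a singular integral of a vector-valued $L^1$ function points in a locally constant direction.

**Table of Contents**

1. Introduction and statement of results
2. Classical estimates and an extrapolation lemma
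3. The direction of a singular integral at large heights
4. Linear algebra and local rigidity in one parameter
5. The two-parameter distribution inequality: Proof of Theorem 1.4
6. Product and flag Hardy spaces: Proofs of Theorems 1.1 and 1.2

## 1. Introduction and statement of results

Stein and Weiss [SW] introduced the Hardy spaces of $\mathbb R^n$ by means of singular integrals: $f\in H^1$ when $f$ and its Riesz transforms are integrable. By the duality theorem of C. Fefferman and Stein [FS], this is equivalent to the decomposition $BMO=L^\infty+\sum R_jL^\infty$. Fefferman asked which other operators could replace the Riesz transforms.

For smooth multipliers $\theta=(\theta_1,\dots,\theta_N)$, homogeneous of degree zero, the answer is that $\theta(\xi)$ and $\theta(-\xi)$ must be linearly independent for every $\xi\ne0$. Janson [J] proved the necessity. Uchiyama [U1] proved the sufficiency and later reached $H^p$ for $p$ near $1$ [U2]. Christ and Geller [CG] carried his method to homogeneous groups.

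The product Hardy spaces were developed by Gundy and Stein [GS] and by Chang and R. Fefferman [CF1, CF2]. Han and Lu [HL] constructed Hardy spaces for the flag singular integrals of Müller–Ricci–Stein [MRS] and Nagel–Ricci–Stein [NRS]. They proved that these operators map $H^p_F$ into $L^p$, and they obtained duality and a Calderón–Zygmund decomposition. For recent work on the flag setting see [FLM, HLWW].

The converse question is when integrability of the images forces a function into the Hardy space. The answer is positive for iterated Riesz transforms, for the flag Riesz transforms (Han–Lee–Li–Wick [HLLW]), and for iterated Christ–Geller systems (Cowling–Fan–Li–Yan [CFLY]). In every case known to me, the system consists of compositions of one-parameter characterizing systems, and the parameters are treated in turn. This leaves two questions.

**Question 1.** Which systems of two-parameter singular integrals characterize the product and flag Hardy spaces?

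**Question 2.** Which systems give a Fefferman–Stein decomposition of product and flag $BMO$?

Iteration cannot answer them. If $F=\theta(D_x,D_y)f$ and $y$ is frozen, the Fourier transform of $F(\cdot,y)$ at $\xi$ ranges over the span of all the vectors $\theta(\xi,\eta)$. This span may be all of $\mathbb C^N$, so the slices of $F$ need not satisfy any equation.

We now state the results. Let $\psi_j$ denote a smooth radial dyadic partition of unity. The product norm and the flag norm of [HL] are
$$\|f\|_{H^p}=\Big\|\Big(\sum_{j,k}|\psi_j(D_x)\psi_k(D_y)f|^2\Big)^{1/2}\Big\|_p,\qquad \|f\|_{H^p_F}=\Big\|\Big(\sum_{j,k}|\psi_j(D_x,D_y)\psi_k(D_y)f|^2\Big)^{1/2}\Big\|_p .$$
Their duals for $p=1$ are $BMO$ and $BMO_F$ [CF1, HL]. Let $\mathcal S_0$ be the dense class of Schwartz functions with compact spectrum in $\{\xi\neq0,\eta\ne0\}$; in the flag case we require only $\eta\ne0$. Functions on spheres are always extended to be homogeneous of degree zero.

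**Theorem 1.1.** *Let $\theta:S^{n-1}\times S^{m-1}\to\mathbb C^N$ be smooth, and let $T_j=\theta_j(D_x,D_y)$. The following are equivalent.*

(a) *For every $(\xi,\eta)$, the four vectors $\theta(\pm\xi,\pm\eta)$ are linearly independent.*

(b) *There is $p_0<1$ such that $\|f\|_{H^p}\approx\sum_j\|T_jf\|_p$ for $p_0\le p\le1$ and $f\in\mathcal S_0$.*

(c) *$\|f\|_{H^1}\approx\sum_j\|T_jf\|_1$ for $f\in\mathcal S_0$.*

(d) *Every $b\in BMO$ can be written as $\sum_jT_j^*g_j$ with $g_j\in L^\infty$.*

*When these hold, a function $f\in L^1$ belongs to $H^1$ if and only if all the $T_jf$ belong to $L^1$.*

Projecting a homogeneous product kernel on $\mathbb R^{n+m}\times\mathbb R^m$, as in [HL], gives a flag kernel with symbol $\theta((\xi,\eta),\eta)$.

**Theorem 1.2.** *Let $\theta:S^{n+m-1}\times S^{m-1}\to\mathbb C^N$ be smooth, and let $T_j$ have symbol $\theta_j((\xi,\eta),\eta)$. Then Theorem 1.1 holds for $H^p_F$ and $BMO_F$, with* (a) *replaced by the following two conditions.*

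(a$_1$) *If $\eta\neq0$, the vectors $\theta((\xi,\eta),\eta)$ and $\theta((-\xi,-\eta),-\eta)$ are linearly independent.*

(a$_2$) *If $\xi\ne0$ and $\eta\ne0$, the four vectors $\theta((\pm\xi,0),\pm\eta)$ are linearly independent.*

As an illustration, let $R_j$ and $R_k'$ be the Riesz transforms in $x$ and $y$. The classical system has $(n+1)(m+1)$ operators, but $2(n+m)$ are enough.

**Corollary 1.3.** *A function $f\in L^1$ lies in the product space $H^1$ if and only if all $R_jf$, all $R'_kf$ and all the sums $\sum_{j+k=l}R_jR_k'f$ are integrable.*

Indeed, (a) holds because a product of two nonzero polynomials is nonzero.

Both theorems follow from one estimate. Call the points $(\pm\xi,\pm\eta)$ the *reflections* of $\omega=(\xi,\eta)$.

**Theorem 1.4.** *Let $\theta:S^{n-1}\times S^{m-1}\to\mathbb C^N$ be smooth, and let $\Sigma\subset S^{n-1}\times S^{m-1}$ be compact. Suppose that, for every $\omega$, the values of $\theta$ at those reflections of $\omega$ that lie in $\Sigma$ are linearly independent. Then there are $p_0<1$ and a neighborhood $\Sigma'$ of $\Sigma$ such that*
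$$\|f\|_{H^p}\le C\|\theta(D)f\|_p,\qquad p_0\le p\le1,$$
*for every $f\in\mathcal S_0$ whose frequencies have their directions in $\Sigma'$.*

The proof has four steps.

1. An extrapolation lemma reduces the theorem to showing that a weak type $(1,1)$ constant, averaged over $K$ dyadic heights, tends to zero. This uses a Calderón–Zygmund decomposition of the kind found in [CF2, HL].
2. For an arbitrary vector-valued $L^1$ function of $x$, we show that at most heights its singular integrals point in a direction $\nu$ that was fixed at a much lower height.
3. On cubes in the $y$ variable where $\nu$ is nearly constant, the rank condition forces the singular integrals to be nearly constant.
4. The remaining cubes are controlled by a Carleson family that is also fixed at the lower height. On these we apply step 2 again, to pairs of points $y,y'$.

Step 2 is related to Janson's martingale argument [J] and to the blow-up method for measures of De Philippis and Rindler [DR]. Step 1 is in the spirit of Šneĭberg's stability theorem [Sn]. The passage from flags to products is the lifting of [MRS]. Steps 1 and 2 also give a new proof of Uchiyama's theorem. The case of three or more parameters is not settled here.

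## 2. Classical estimates and an extrapolation lemma

We write
$$\langle h\rangle_{r,J}=\Big(\frac1{|J|}\int_J|h|^r\Big)^{1/r},\qquad M_rh(x)=\sup_{J\ni x}\langle h\rangle_{r,J},\qquad [h]_k=2^k\,|\{|h|>2^k\}| ,$$
where $J$ runs over cubes. Thus $\sum_k[h]_k\le2\|h\|_1$ and $\sum_k2^{k(p-1)}[h]_k\approx\|h\|_p^p$. A property holds on $J$ *up to a fraction* $\delta$ if it fails on a set of measure at most $\delta|J|$.

The *Whitney cubes* of an open set $\Omega\subset\mathbb R^d$ of finite measure are the maximal dyadic cubes $Q$ with $100d\,Q\subset\Omega$. The cubes $5Q$ have bounded overlap. If $\Omega'\subset\Omega$, each Whitney cube of $\Omega'$ lies in one of $\Omega$. If $Q$ is a Whitney cube of $\{M_rh>\lambda\}$, then
$$\langle h\rangle_{r,Q'}\le C\lambda\quad\text{for all cubes }Q'\supset Q. \tag{2.1}$$

**A universal singular integral.** Fix a large integer $a$. Give the Sobolev space $W^{-a,2}(S^{d-1})$ the conjugation $\bar u(\xi)=\overline{u(-\xi)}$, and let $\mathcal H_d$ be the real Hilbert space of its fixed points. Let $\mathcal T$ be the Fourier multiplier with symbol $\xi\mapsto\delta_{\xi/|\xi|}$, so that
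$$\langle\mathcal Tf(x),\phi\rangle=\phi(D)f(x),\qquad\phi\in C^\infty(S^{d-1}).$$
For large $a$ the symbol has as many derivatives as we need. Hence $\mathcal T$ is a Calderón–Zygmund operator taking real functions to $\mathcal H_d$-valued functions.

If $\Phi$ takes values in a real Hilbert space $\mathcal H$, then $\mathcal T\Phi$ takes values in $\mathcal H_d\otimes\mathcal H$. No constant below depends on $\mathcal H$. The values at $x$ of $\Phi$ and of its Riesz transforms are bounded linear images of $\mathcal T\Phi(x)$.

Let $\mathcal T_*$ be the maximal truncation, and put $\Phi^\natural=M_1\Phi+\mathcal T_*\Phi+|\mathcal T\Phi|$. By the standard theory [S], for every cube $Q$,
$$|\{\Phi^\natural>\lambda\}|\le \frac{C\|\Phi\|_1}{\lambda},\qquad \langle\Phi\rangle_{1,3Q}+|\mathcal T(\Phi1_{(2Q)^c})(x)|\le C\Phi^\natural(x^*)\quad(x,x^*\in Q). \tag{2.2}$$

**Hardy spaces.** Fix $q=1-\frac1{4(n+m)}$ and $p_*=(1+q)/2$.

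Let $\Phi^*$ be the grand maximal function. We take as test functions the unit ball of a weighted $L^2$-Sobolev space of high order; then $\Phi^*$ also controls Hilbert-valued test functions. Let $\Phi^{lo}=\varphi(D)\Phi$, where $\varphi\in C_c^\infty$ is real, radial and equal to $1$ near $0$, and let $\Phi^{hi}=\Phi-\Phi^{lo}$.

For $L^2$ functions, uniformly in $q\le p\le1$, we have [FS, G, S]
$$\|\Phi\|_p+\|\Phi^*\|_p\lesssim\|\Phi\|_{H^p}\approx\|\mathcal T\Phi\|_p,\qquad \|\Phi\|_p\lesssim\|\Phi\|_{h^p}\approx\|\mathcal T\Phi^{hi}\|_p+\|\Phi^{lo}\|_p . \tag{2.3}$$
Here $H^p$ and $h^p$ are the one-parameter Hardy space and local Hardy space. The Hilbert-valued statements follow from the scalar ones by Gaussian averaging.

By iteration, the product norm satisfies $\|F\|_{H^p}\approx\|\mathcal T_y\mathcal T_xF\|_p$. Also, smooth multipliers on $S^{n-1}\times S^{m-1}$ are bounded on the product space $H^p$ and from it to $L^p$.

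Let $X^p$ be either the Hilbert-valued $h^p$ or the product $H^p$, normed by its square function. For $f\in X^p\cap L^2$ and $p_*\le p\le1$, there are Calderón–Zygmund decompositions $f=g_k+b_k$ and numbers $e_k$, $k\in\mathbb Z$, with
$$2^{-k}\|g_k\|_2^2+2^{k(1-q)}\|b_k\|_{X^q}^q\le e_k,\qquad \sum_k2^{k(p-1)}e_k\le C\|f\|_{X^p}^p . \tag{2.4}$$
To obtain them, expand $f$ in wavelets. Put into $b_k$ the terms whose rectangle has more than half its measure in the set where the discrete square function exceeds $2^k$. See [CF2], [JT] and [HL, Section 6].

**Lemma 2.1.** *Let $\mathcal L$ be a linear map and $\mathcal N$ a map with nonnegative values, both bounded from $X^q$ to $L^q$ and on $L^2$. Let $T$ be a map with nonnegative values such that $T(f+f')\le Tf+\mathcal Nf'$. Suppose that for every $\epsilon>0$ there is $C_\epsilon$ such that*
$$\sum_{k_0<k\le k_0+K}[Tf]_k\le\epsilon\|f\|_{X^1}+C_\epsilon K^{7/8}\|\mathcal Lf\|_1 \tag{2.5}$$
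*for all $k_0$, $K$ and $f\in X^1\cap L^2$. Then for every $\epsilon>0$ there are $p_0\in[p_*,1)$ and $C$ such that*
$$\|Tf\|_p^p\le\epsilon\|f\|_{X^p}^p+C\|\mathcal Lf\|_p^p,\qquad p_0\le p\le1,\quad f\in X^p\cap L^2 .$$

**Proof.** Put $k_1=k_0+K$, $\bar e=e_{k_0}+e_{k_1}$ and
$$G=g_{k_1}-g_{k_0}=b_{k_0}-b_{k_1},$$
so that $f=g_{k_0}+G+b_{k_1}$. Let $u$ be any of $\mathcal Lg_{k_0}$, $\mathcal Lb_{k_1}$, $\mathcal Ng_{k_0}$, $\mathcal Nb_{k_1}$. By (2.4) and Chebyshev's inequality,
$$\sum_{k_0-2\le k\le k_1}[u]_k\le C\bar e. \tag{2.6}$$

Estimate $\mathcal LG$ by its $L^q$ norm where $|\mathcal LG|\le2^{k_0}$, by its $L^2$ norm where $|\mathcal LG|\ge2^{k_1}$, and by (2.6) in between. This gives
$$\|\mathcal LG\|_1\le C\bar e+C\sum_{k_0-2\le k\le k_1}[\mathcal Lf]_k .$$
Next apply the inequality $s\le2^{k(1-q)}s^q+2^{-k}s^2$ to the square function of $g_{k+1}-g_k=b_k-b_{k+1}$. Summing in $k$, we get $\|G\|_{X^1}\le C\sum_{k_0\le k\le k_1}e_k$.

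Now (2.5) for $G$, together with (2.6), yields
$$\sum_{k_0<k\le k_1}[Tf]_{k+2}\le C\epsilon\sum_{k_0\le k\le k_1}e_k+C_\epsilon K^{7/8}\Big(\bar e+\sum_{k_0-2\le k\le k_1}[\mathcal Lf]_k\Big).$$
Assume $(1-p)K\le1$, so that the weights $2^{k(p-1)}$ are comparable throughout each of these sums. Multiply by $2^{k_0(p-1)}/K$ and sum over $k_0$. The result is
$$\|Tf\|_p^p\le C(\epsilon+C_\epsilon K^{-1/8})\|f\|^p_{X^p}+C_\epsilon K^{7/8}\|\mathcal Lf\|_p^p .$$
Choose $\epsilon$ small, then $K$ large, then $p_0$ close to $1$. **Q.E.D.**

## 3. The direction of a singular integral at large heights

For a unit vector $\nu\in\mathcal H$, let $\Pi_\nu$ be the orthogonal projection onto $\nu^\perp$. It acts on tensor products through the factor $\mathcal H$. No equation is imposed on $\Phi$ in this section.

**Proposition 3.1.** *Let $\Phi\in L^1\cap L^2(\mathbb R^d;\mathcal H)$, and let $w=M_{1/2}h$, where $h\ge\Phi^\natural$ a.e. Let $L\ge1$ be an integer and $k_j=k_0+jL$. Suppose the sets $\Omega_j=\{w>2^{k_j}\}$ have finite measure. Then there are unit vector fields $\nu_j$, constant on each Whitney cube of $\Omega_j$, such that*
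$$\sum_{j=0}^{L-1}\ \sum_{k_j<k\le k_{j+1}}[\Pi_{\nu_j}\mathcal T\Phi]_k\le CL^{3/2}\|\Phi\|_1+C\sum_{j=0}^L2^{k_j}|\Omega_j| .$$

**Proof.** Almost everywhere off $\Omega_j$ we have $|\mathcal T\Phi|\le2^{k_j}$. So the values of $\nu_j$ there are irrelevant, and the estimate is trivial for bounded $L$. Assume that $L$ is large.

For the Whitney cubes $Q$ of $\Omega_j$, take the usual smooth partition of unity $\phi_Q$. It is supported in $3Q$, with $\phi_Q\ge c$ on $2Q$ and $|\nabla\phi_Q|\le C/\ell(Q)$. Choose a unit vector $\nu_Q$ with $\int\Phi\phi_Q=\nu_Q|\int\Phi\phi_Q|$, and let $\nu_j=\nu_Q$ on $Q$. Put
$$D_j=\int_{\Omega_j^c}|\Phi|+\sum_Q\Big|\int\Phi\phi_Q\Big|,\qquad 0\le D_j\le\|\Phi\|_1 .$$

Fix $j$. Denote the Whitney cubes of $\Omega_j$ by $Q$ and those of $\Omega_{j+1}$ by $Q'$. Write
$$\Phi=g+\sum_{Q'}b_{Q'},\qquad b_{Q'}=(\Phi-c_{Q'})\phi_{Q'},$$
with constants $c_{Q'}$ chosen so that $\int b_{Q'}=0$. Then $\|g\|_1\le D_{j+1}$ and $\|b_{Q'}\|_1\le2\int|\Phi|\phi_{Q'}$.

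Since $Q'\subset\{M_{1/2}h>2^{k_{j+1}}\}$, the weak type inequality shows that some cube at least as large as $Q'$, and meeting it, has $\langle h\rangle_{1/2}\ge c2^{k_{j+1}}$. Hence $\Omega_j$ contains the dilate of $Q'$ by the factor $c2^{L/2d}$. It follows that
$$\ell(Q')\le\kappa\,\ell(Q)\quad\text{whenever }3Q\cap3Q'\ne\emptyset,\qquad\text{where }\kappa=C2^{-L/2d}.$$
In particular $|\int b_{Q'}\phi_Q|\le C\kappa\|b_{Q'}\|_1$. Therefore
$$\sum_Q\int\big(|g|-\langle g,\nu_Q\rangle\big)\phi_Q\le\Delta_j:=D_{j+1}-D_j+C\kappa\|\Phi\|_1 .$$
Since $|\Pi_\nu g|^2\le2|g|(|g|-\langle g,\nu\rangle)$, the Cauchy–Schwarz inequality gives
$$\sum_Q\int_{2Q}|\Pi_{\nu_Q}g|\le C(\Delta_j\|\Phi\|_1)^{1/2}. \tag{3.1}$$

Let $b^Q$ be the sum of those $b_{Q'}$ with $3Q'\subset2Q$. The function $\Phi-g1_{2Q}-b^Q$ is the sum of $\Phi1_{(2Q)^c}$ and a function supported in $2Q\setminus\frac32Q$ with $L^1$ norm at most $2\int_{3Q}|\Phi|$. By (2.1) and (2.2), its image under $\mathcal T$ is $O(2^{k_j})$ on $Q$. Thus on $Q$,
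$$|\Pi_{\nu_Q}\mathcal T\Phi|\le|\mathcal T(1_{2Q}\Pi_{\nu_Q}g)|+|\mathcal Tb^Q|+C2^{k_j}.$$

Apply the weak type inequality and (3.1) to the first term. For the second, cancellation gives $\sum_Q\int_{Q\setminus\Omega_{j+1}}|\mathcal Tb^Q|\le C\|\Phi\|_1$. Hence
$$\sum_{k_j<k\le k_{j+1}}[\Pi_{\nu_j}\mathcal T\Phi]_k\le CL(\Delta_j\|\Phi\|_1)^{1/2}+C\|\Phi\|_1+C2^{k_j}|\Omega_j|+C2^{k_{j+1}}|\Omega_{j+1}| .$$
Finally, $\sum_{j<L}\Delta_j\le C\|\Phi\|_1$ by telescoping. Sum over $j$ and use the Cauchy–Schwarz inequality. **Q.E.D.**

Define $\mathcal D\Phi(x)=\inf_\nu|\Pi_\nu\mathcal T\Phi(x)|$. This is the distance from $\mathcal T\Phi(x)$ to the pure tensors. Taking $h=\Phi^\natural$ and $L\approx K^{1/2}$, we obtain the following.

**Corollary 3.2.** *For all $k_0$ and $K$,*
$$\sum_{k_0<k\le k_0+K}[\mathcal D\Phi]_k\le CK^{3/4}\|\Phi\|_1.$$

## 4. Linear algebra and local rigidity in one parameter

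Throughout Sections 4 and 5, $B(\xi,\eta)$ is a fixed smooth complex $N\times N$ matrix function on $S^{n-1}\times S^{m-1}$ with $B(-\xi,-\eta)=\overline{B(\xi,\eta)}$. A function $F\in L^2(\mathbb R^{n+m};\mathbb R^N)$ is *admissible* if
$$B(\xi,\eta)\hat F=\hat F,\qquad B(\xi,-\eta)\hat F=B(-\xi,\eta)\hat F=B(-\xi,-\eta)\hat F=0 . \tag{4.1}$$

Let $\mathcal K=\mathcal H_n\otimes\mathbb R^N$. For fixed $\eta$, let $B_{\sigma\tau}$ be multiplication by $B(\sigma\xi,\tau\eta)$ on the complexification $\mathcal K^{\mathbb C}$, and put
$$\mathcal C(\eta)=(B_{++}-I,\ B_{+-},\ B_{-+},\ B_{--}).$$
Call $A\in L^2(\mathbb R^m;\mathcal K)$ *admissible* if $\mathcal C(\eta)\hat A(\eta)=0$. In that case $\mathcal C\,\mathcal TA(y)=0$ a.e., where $\mathcal C$ acts by multiplication on $\mathcal K^{\mathbb C}$-valued distributions on $S^{m-1}$. If $F$ is admissible, then so is $\mathcal T_xF(x,\cdot)$ for almost every $x$.

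A subspace $E\subset\mathcal K$ is *simple* if it has the form $\mathcal H_n\otimes\nu$ or $\alpha\otimes\mathbb R^N$. The rank condition enters only through the next lemma.

**Lemma 4.1.** *Let $E$ be simple and $e\in\mathcal K$. If $U\in\mathcal H_m\otimes\mathcal K$ and $\mathcal CU=0$, then*
$$|U|\le C\operatorname{dist}\big(U,\ \mathcal H_m\otimes(E+\mathbb Re)\big),$$
*with $C$ depending only on $B$.*

**Proof.** We first claim that $|v|\le C|\mathcal C(\eta)v|$ for all $\eta$ and all $v\in(E+\mathbb Re)^{\mathbb C}$.

After multiplying $v$ by a unimodular number, we may assume that its coefficient on $e$ is real. Then $d=v-\bar v$ lies in $iE$. Every element of $E$ is a pure tensor, so $d=i\alpha\otimes\nu$ with a real unit vector $\nu$.

Write $\simeq$ for equality up to $O(|\mathcal C(\eta)v|)$. The symmetry of $B$ gives $\overline{B_{\sigma\tau}v}=B_{\sigma,-\tau}\bar v$. Hence
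$$B_{++}d\simeq v,\qquad B_{+-}d\simeq-\bar v,\qquad B_{-+}d\simeq B_{--}d\simeq0 .$$
Put $S(\xi)=B(\xi,\eta)+B(\xi,-\eta)$. Then $\overline{S(\xi)}=B(-\xi,\eta)+B(-\xi,-\eta)$, and so $(I-S)d\simeq0$ and $\overline{S}d\simeq0$.

Because $\nu$ is real,
$$|(I-S)\nu|^2+|\overline S\nu|^2=|(I-S)\nu|^2+|S\nu|^2\ge\tfrac12$$
at every $\xi$. So the smooth vector function $((I-S)\nu,\overline S\nu)$ has a smooth left inverse, with bounds independent of $\nu$ and $\eta$. Therefore $\alpha\simeq0$, and $v\simeq B_{++}d\simeq0$. This proves the claim.

Let $P$ be the orthogonal projection onto $(E+\mathbb Re)^{\mathbb C}$. By the claim, $P\mathcal C^*\mathcal CP$ is invertible on the range of $P$, and the inverse is uniformly smooth in $\eta$. Since $\mathcal CU=0$,
$$PU=-(P\mathcal C^*\mathcal CP)^{-1}P\mathcal C^*\mathcal C\,(I-P)U .$$
Smooth operator-valued functions act boundedly on Sobolev spaces. Hence $|PU|\le C|(I-P)U|$. **Q.E.D.**

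The next lemma says that if an admissible function is close in measure to a simple subspace, then its singular integrals are close in measure to a constant.

**Lemma 4.2.** *There is $r\in(\frac12,1)$ with the following property. For every $\epsilon>0$ there are $R\ge4$ and $\delta>0$ such that, whenever $A$ is admissible, $J$ is a cube, $E$ is simple, and*

(i) *$\langle A^*\rangle_{r,J'}\le\Lambda$ for all cubes $J'\supset J$,*

(ii) *$\operatorname{dist}(A,E)\le\delta\Lambda$ on $RJ$ up to a fraction $\delta$,*

*there is a constant $c$ with $|\mathcal TA-c|\le\epsilon\Lambda$ on $J$ up to a fraction $\epsilon$.*

**Proof.** Put $T\Psi=\mathcal D\Psi^{hi}+|\Psi^{lo}|$. By Corollary 3.2, $T$ satisfies (2.5) on $h^1$, with $\mathcal L=I$ and $\mathcal N\Psi=|\mathcal T\Psi^{hi}|+|\Psi^{lo}|$. Lemma 2.1 therefore gives $p<1$ with
$$\|T\Psi\|_p^p\le\epsilon_0\|\Psi\|_{h^p}^p+C\|\Psi\|_p^p . \tag{4.2}$$
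Here $\epsilon_0$ is a small constant, fixed below in terms of $B$ alone. Set $r=(1+p)/2$.

Let $Y$ be the projection of $A$ onto $E^\perp$. By Lemma 4.1,
$$|\mathcal TA(y)-\mathcal TA(y')|\le C|\mathcal TY(y)-\mathcal TY(y')|,\qquad |\mathcal TY^{hi}|\le C\,\mathcal DY^{hi}. \tag{4.3}$$
So it suffices to show that $\mathcal TY$ is close to a constant.

By homogeneity we may assume that $\Lambda=1$ and that $RJ$ is centered at $0$ with side $\rho$, a large number at our disposal. Let $\chi$ be a standard smooth cutoff, supported in $RJ$ and equal to $1$ on $\frac R2J$. Put $\Psi=\chi Y$.

Choose $y_0\in J$ with $A^*(y_0)\le1$. Split the kernel of $\mathcal T$ into dyadic annuli. For $y\in J$ this gives
$$|\mathcal T(Y-\Psi)(y)-\mathcal T(Y-\Psi)(y_0)|\le C/R .$$
Fix $R$ so that this is a small multiple of $\epsilon$. It remains to show that $\mathcal T\Psi$ is small in measure on $J$.

The operator $\Psi\mapsto\mathcal T\Psi^{hi}$ is a sum of convolutions at dyadic scales $t\lesssim1$. Commuting the piece at scale $t$ with $\chi$ gains a factor $t/\rho$. Hence
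$$u:=|\mathcal T\Psi^{hi}-\chi\mathcal TY^{hi}|\le C\rho^{-1}(1+|y|/\rho)^{-2m}A^*(y),$$
and $\|u\|_p^p\le C\rho^{m-p}$ by (i).

By (4.3), $|\mathcal T\Psi^{hi}|\le C\mathcal D\Psi^{hi}+Cu$. So (2.3) gives
$$\|\Psi\|_{h^p}^p\le C_0\|T\Psi\|_p^p+C\rho^{m-p},$$
where $C_0$ does not depend on $p$. Take $\epsilon_0=1/(2C_0)$ in (4.2). The norm $\|\Psi\|_{h^p}$ is finite because $\Psi\in L^2$ has compact support, so we may absorb it:
$$\|\Psi\|_{h^p}^p\le C\|\Psi\|_p^p+C\rho^{m-p}.$$

By (i), (ii) and Hölder's inequality, $\|\Psi\|_p^p\le C\rho^m(\delta^p+\delta^{1-p/r})$. This is at most $\rho^{m-p}$ once $\delta$ is small in terms of $\rho$. Then
$$\|\mathcal T\Psi^{hi}\|_p^p\le C\rho^{m-p},\qquad \|\Psi^{lo}\|_1\le C\|\Psi^{lo}\|_p\le C\rho^{m/p-1},$$
where we used that $\Psi^{lo}$ is band-limited. By the weak type inequality, for each $\beta>0$,
$$|\{|\mathcal T\Psi|>\beta\}|\le C_\beta(\rho^{m-p}+\rho^{m/p-1}).$$
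Both exponents are less than $m$, while $|J|=(\rho/R)^m$. Choose $\rho$ large and then $\delta$ small. **Q.E.D.**

We record one elementary inequality. If $c$ lies in a tensor product of real Hilbert spaces and $\nu,\nu'$ are unit vectors in one of the factors, then
$$|c|\sin\angle(\nu,\nu')\le2|\Pi_\nu c|+|\Pi_{\nu'}c| . \tag{4.4}$$
To see this, write $c=\alpha\otimes\nu+\Pi_\nu c$ and apply $\Pi_{\nu'}$.

## 5. The two-parameter distribution inequality: Proof of Theorem 1.4

**Theorem 5.1.** *For every $\epsilon>0$ there is $C_\epsilon$ such that, for all admissible $F\in H^1\cap L^2$ and all $k_0$ and $K$,*
$$\sum_{k_0<k\le k_0+K}[\mathcal T_y\mathcal T_xF]_k\le\epsilon\|F\|_{H^1}+C_\epsilon K^{7/8}\|F\|_1 .$$

**Proof.** We may assume that $K=L^2$ and $\epsilon<1/4$. Put $A=\mathcal T_xF$ and $U=\mathcal T_yA$. Let $A^*$ be the grand maximal function in $y$. With $r$ from Lemma 4.2, define
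$$W=M_r^y(A^*+|U|),\qquad W(x,J)=\sup_{J'\supset J}\big\langle A^*(x,\cdot)+|U(x,\cdot)|\big\rangle_{r,J'} .$$
Since $r<1$, we have $\|W\|_1\le C\|F\|_{H^1}$.

Let $h=F^\natural$, formed in the $x$ variable, and let $w=M^x_{1/2}M^y_{1/2}h$. Then $|A|\le h\le M^y_{1/2}h\le w$ a.e. The operators $M_{1/2}$ are bounded on weak $L^1$, so
$$|\{w>\lambda\}|\le C\|F\|_1/\lambda . \tag{5.1}$$

Constants are chosen in the following order, each depending only on the earlier ones.

- $R$ and $\delta$ are given by Lemma 4.2 for $\epsilon$.
- $\delta_1$ is small, and $\gamma=\epsilon\delta_1$.
- $\epsilon'$ is small, and $R'$, $\delta'$ are given by Lemma 4.2 for $\epsilon'$.
- $\delta_2$ is a small power of $2$.

The constants $C_\epsilon$ may depend on all of these, but not on $L$.

**Step 1: frozen directions.** Let $k_j=k_0+jL$, and call $(k_j,k_{j+1}]$ the $j$-th block. For almost every $y$, apply Proposition 3.1 to $F(\cdot,y)$ and $w(\cdot,y)$. We obtain unit vectors $\nu_j(x,y)\in\mathbb R^N$, constant in $x$ on the Whitney cubes of
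$$\Omega_j(y)=\{x:w(x,y)>2^{k_j}\}.$$
Integrating in $y$ and using (5.1),
$$\sum_{j<L}\ \sum_{k_j<k\le k_{j+1}}[\Pi_{\nu_j}A]_k\le CL^{3/2}\|F\|_1 . \tag{5.2}$$

**Step 2: rough cubes.** Fix $j$ and $x$, and put $\pi(y)=\Pi_{\nu_j(x,y)}$. Take $3^m$ dyadic grids in $\mathbb R^m$ such that every cube lies in a grid cube at most six times as large. Let $t$ be a small power of $2$. In each grid, let $\pi'$ be the average of $\pi$ over the cubes of side $t$.

In each grid we select *rough* cubes of side greater than $t$, working from small cubes to large ones. Suppose the proper subcubes of $J$ have been examined. Let $\pi^J$ equal the average of $\pi$ on each maximal rough proper subcube of $J$, and let it equal $\pi'$ on the rest of $J$. Let $\pi_J$ be the average of $\pi$ over $J$. Declare $J$ rough if
$$\int_J|\pi^J-\pi_J|^2\ge\delta_1|J|.$$
For distinct rough cubes of one grid, these integrals are sums over disjoint sets of squared Haar coefficients of $\pi$. This gives three properties.

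(R1) Whether $J$ is rough depends only on $\pi|_J$. If it is rough, then $\int_J|\pi-\pi_J|^2\ge\delta_1|J|$.

(R2) The rough cubes contained in a set $O$ have $\sum|J|\le C\delta_1^{-1}|O|$.

(R3) For every grid cube $\hat J$ there is a matrix $\pi_0$ with $\int|\pi'-\pi_0|^2\le\delta_1|\hat J|$. Here the integral is over the part of $\hat J$ not covered by rough cubes of that grid contained in $\hat J$.

**Step 3: a good-$\lambda$ inequality.** Let $\Lambda=2^k$, with $k$ in the $j$-th block. For fixed $x$, put
$$Z=\{y:|\Pi_{\nu_j}A|>\delta_2\Lambda\}\ \cup\ \{y:|A|>\delta_2\Lambda,\ \text{and }|\pi-\pi'|>\delta_1\text{ for some grid}\}.$$
As $t\to0$, the $(x,y)$-measure of the second set tends to zero. We fix $t$ so small that this measure is at most $2^{-k}L^{-2}\|F\|_1$ for each of our $L^2$ values of $k$. No other estimate depends on $t$.

Call a rough cube *loud* if $|A|>\delta_1\Lambda$ on more than a fraction $\delta_1$ of it. Let $Z'$ be the union of the loud cubes. We claim that
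$$|\{y:|U|>C_1\Lambda\}|\le\epsilon\,|\{y:W>\Lambda\}|+C\delta_1^{-1}(|Z|+|Z'|), \tag{5.3}$$
where $C_1$ does not depend on $\epsilon$.

Let $J$ be a Whitney cube of $\{y:W>\Lambda\}$. By (2.1), $W(x,J)\le C\Lambda$. Choose a grid cube $\hat J\supset RJ$ of comparable size.

The cubes $J$ for which $Z\cup Z'$ occupies more than a fraction $\delta_1$ of $\hat J$ lie in $\{M_11_{Z\cup Z'}>\delta_1\}$. They account for the last term of (5.3).

For any other $J$, discard from $\hat J$ the following sets:

- the set $Z\cup Z'$;
- in each maximal rough subcube that is not loud, the points where $|A|>\delta_1\Lambda$;
- outside the rough subcubes, the points where $|\pi'-\pi_0|>\delta_1^{1/4}$;
- the points where $|A|>\delta_1^{-1/8}\Lambda$.

By (R3) and the bound on $W(x,J)$, we have discarded a fraction $O(\delta_1^{r/8})$ of $\hat J$. At each remaining point, either $|A|\le\delta_1\Lambda$, or else
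$$|\pi-\pi_0|\le2\delta_1^{1/4},\qquad|\pi A|\le\delta_2\Lambda,\qquad|A|\le\delta_1^{-1/8}\Lambda .$$
Let $\nu$ be the value of $\nu_j$ at one point of the second kind, or any unit vector if there is no such point. Then $|\Pi_\nu A|\le5\delta_1^{1/8}\Lambda$ at all remaining points.

If $\delta_1$ is small, Lemma 4.2 applies with $E=\mathcal H_n\otimes\nu$. So $|U-c|\le C\epsilon\Lambda$ on $J$ up to a fraction $\epsilon$. Since $\langle U\rangle_{r,J}\le C\Lambda$, we have $|c|\le C\Lambda$. This proves (5.3).

**Step 4: loud cubes produce many bad pairs.** The loud cubes with $W(x,J)>\Lambda/\gamma$ lie in $\{W>\Lambda/\gamma\}$. Those in which $Z$ occupies more than a fraction $\delta_2$ lie in $\{M_11_Z>\delta_2\}$. Call the remaining loud cubes *critical*. Then
$$|Z'|\le|\{y:W>\Lambda/\gamma\}|+C\delta_2^{-1}|Z|+\sum_{J\text{ critical}}|J| . \tag{5.4}$$

Let $J$ be critical, and put $J^*=R'J$. We first show that, for every unit vector $\alpha\in\mathcal H_n$,
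$$\operatorname{dist}(A,\alpha\otimes\mathbb R^N)>\delta'\Lambda/\gamma\quad\text{on more than a fraction }\delta'\text{ of }J^*. \tag{5.5}$$

Suppose not. By Lemma 4.2 at height $\Lambda/\gamma$, there is $c\in\mathcal K$ with $|A-c|\le C\epsilon'\Lambda/\gamma$ on $J$ up to a fraction $\epsilon'$. Since $J$ is loud and $\epsilon'$ is small, $|c|\ge\delta_1\Lambda/2$. Also
$$|\pi(y)c|\le(\delta_2+C\epsilon'/\gamma)\Lambda$$
on $J$ up to a fraction $\epsilon'+\delta_2$. By (4.4), any two of the corresponding matrices $\pi(y)$ differ by at most $C(\delta_2+\epsilon'/\gamma)/\delta_1$. For small $\epsilon'$ and $\delta_2$ this contradicts (R1). Thus (5.5) holds.

Now define
$$d(x;y,y')=\operatorname{dist}\Big(\big(A(x,y),A(x,y')\big),\ \{\alpha\otimes z:\alpha\in\mathcal H_n,\ z\in\mathbb R^{2N}\}\Big).$$
Fix $y'\in J$ with $|A(y')|>\delta_1\Lambda$. Let $\alpha$ be a unit vector minimizing $\operatorname{dist}(A(y'),\alpha\otimes\mathbb R^N)$.

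If $d(x;y,y')\le\delta_2\Lambda$, then (4.4), applied to $A(y')$, shows that the unit vector realizing $d$ makes an angle $O(\delta_2/\delta_1)$ with the line through $\alpha$. Therefore
$$\operatorname{dist}(A(y),\alpha\otimes\mathbb R^N)\le\delta_2\Lambda+C(\delta_2/\delta_1)|A(y)| .$$
Since $W(x,J)\le\Lambda/\gamma$, we have $|A|\le P\Lambda$ on $J^*$ up to a fraction $\delta'/2$, where $P$ depends only on $\gamma$ and $\delta'$.

So for small $\delta_2$, (5.5) forces $d(x;y,y')>\delta_2\Lambda$ for at least a fraction $\delta'/2$ of the points $y\in J^*$. Letting $y'$ vary, we conclude that
$$d(x;\cdot,\cdot)>\delta_2\Lambda\ \text{ on at least a fraction }\ \beta=\tfrac12\delta_1\delta'R'^{-m}\ \text{ of }J^*\times J^*. \tag{5.6}$$

**Step 5: counting critical cubes.** Put $\lambda=2^{k_j}$, and assume $k\ge k_j+n_\epsilon$ for a large constant $n_\epsilon$. For each grid cube $J$, define
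$$h_J(x)=\langle h(x,\cdot)\rangle_{1/2,J^*},\qquad\Omega_J=\{x:M_{1/2}h_J(x)>\lambda\}.$$

For $y\in J$ we have $\Omega_J\subset\Omega_j(y)$. Hence $\nu_j(\cdot,y)$ is constant on each Whitney cube $I$ of $\Omega_J$. By (R1), **either $J$ is rough for all $x\in I$, or it is rough for none.** Moreover, if $J$ is loud at $x$, then $h_J(x)\ge c_\epsilon\Lambda>\lambda$. So, apart from a null set, such $x$ lie in $\Omega_J$.

Fix $J$ and $I$. By (2.1) there is $x^*\in I$ with $h_J(x^*)\le C\lambda$. Therefore $h(x^*,y)\le C_\epsilon\lambda$ on $J^*$ up to a fraction $\beta/4$. For two points $y,y'$ satisfying this bound, put
$$\Phi_{y,y'}=\big(F(\cdot,y),F(\cdot,y')\big)1_{2I}.$$
By (2.2),
$$\|\Phi_{y,y'}\|_1\le C_\epsilon\lambda|I|,\qquad d(x;y,y')\le\mathcal D\Phi_{y,y'}(x)+C_\epsilon\lambda\quad(x\in I).$$

Suppose $J$ is critical at $x\in I$. By (5.6), if $n_\epsilon$ is large enough, then $\mathcal D\Phi_{y,y'}(x)>\delta_2\Lambda/2$ for a set of such pairs occupying a fraction $\beta/2$ of $J^*\times J^*$. Apply Corollary 3.2 to each $\Phi_{y,y'}$ and average over the pairs. This gives
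$$\sum_{k_j+n_\epsilon\le k\le k_{j+1}}2^k\,|\{x\in I:J\text{ is critical at height }2^k\}|\le C_\epsilon L^{3/4}\lambda|I| .$$

Multiply by $|J|$, and sum over the pairs $(I,J)$ for which $J$ is rough on $I$. If $x\in\Omega_J$, then $J\subset\{y:w(x,y)>\lambda\}$. So (R2) and (5.1) give
$$\sum_{k_j+n_\epsilon\le k\le k_{j+1}}2^k\int\sum_{J\text{ critical}}|J|\,dx\le C_\epsilon L^{3/4}\lambda\,|\{w>\lambda\}|\le C_\epsilon L^{3/4}\|F\|_1 . \tag{5.7}$$

**Step 6: summation.** Multiply (5.3) by $2^k$, integrate in $x$, and sum over $k_0<k\le k_0+L^2$.

For the first $n_\epsilon$ values of $k$ in each block, note that $Z\cup Z'\subset\{M_{1/2}^yh>c_\epsilon\Lambda\}$. Hence $2^k\int|Z\cup Z'|\,dx\le C_\epsilon\|F\|_1$.

For the other values of $k$, we may assume that $\delta_22^k$ lies in the same block as $2^k$. We then use (5.2), (5.4) and (5.7). Altogether,
$$\sum_k2^k|\{|U|>C_12^k\}|\le C\Big(\epsilon+\frac\gamma{\delta_1}\Big)\|W\|_1+C_\epsilon\big(L+L^{3/2}+L^{7/4}\big)\|F\|_1 .$$
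Since $\gamma=\epsilon\delta_1$ and $L^{7/4}=K^{7/8}$, the theorem follows after shifting $k_0$ and renaming $\epsilon$. **Q.E.D.**

**Proof of Theorem 1.4.** By compactness, the hypothesis also holds for some compact neighborhood $\Sigma''$ of $\Sigma$. We claim that there is a smooth matrix function $B$ such that, for $\omega\in\Sigma''$,
$$B(\omega)\theta(\omega)=\theta(\omega),\qquad B(\omega')\theta(\omega)=0\quad\text{for the other reflections }\omega'\text{ of }\omega .$$
Near a given point, $B$ is subject only to conditions coming from those reflections of the point that lie in $\Sigma''$. The corresponding vectors are independent, so a smooth local solution exists. The conditions are affine in $B$, so a partition of unity gives a global solution.

Let $\phi$ be smooth, supported in $\Sigma''$, and equal to $1$ on a neighborhood $\Sigma'$ of $\Sigma$. Put $\mathcal Lf=(\phi\theta)(D)f$. Then $F=\mathcal Lf$ satisfies (4.1).

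Regard $\mathbb C^N$ as $\mathbb R^{2N}$. In the coordinates $(F,\bar F)$, the real operator $B(D)$ has symbol $B(\omega)\oplus\overline{B(-\omega)}$. In real coordinates this symbol has the symmetry required in Section 4, and $F$ is admissible for it.

By Theorem 5.1, we may apply Lemma 2.1 on the product Hardy space with $Tf=\mathcal Nf=|\mathcal T_y\mathcal T_x\mathcal Lf|$. We obtain
$$\|\mathcal Lf\|_{H^p}^p\le C\epsilon\|f\|_{H^p}^p+C_\epsilon\|\mathcal Lf\|_p^p,\qquad p_0(\epsilon)\le p\le1 .$$

Now let the frequencies of $f\in\mathcal S_0$ have directions in $\Sigma'$. Then $\mathcal Lf=\theta(D)f$. Since $\theta\ne0$ on $\Sigma''$, we recover $f$ from $\mathcal Lf$ by the smooth multiplier $\phi\bar\theta/|\theta|^2$. Hence $\|f\|_{H^p}\le C\|\mathcal Lf\|_{H^p}$. Choose $\epsilon$ small and absorb. **Q.E.D.**

## 6. Product and flag Hardy spaces: Proofs of Theorems 1.1 and 1.2

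**Proof of Theorem 1.1.** Theorem 1.4, with $\Sigma=S^{n-1}\times S^{m-1}$, shows that (a) implies (b). Trivially (b) implies (c). The map $f\mapsto(T_jf)$ from $H^1$ to $(L^1)^N$ is bounded below exactly when its adjoint is onto. So (c) and (d) are equivalent.

Assume (c). Then $\|\phi(D)f\|_1\le C_\phi\|\theta(D)f\|_1$ for every smooth $\phi$. Fix $(\xi_0,\eta_0)$, and let $u$ be a trigonometric polynomial on $\mathbb T^2$ with no frequency on the axes. Test the inequality on
$$f(x,y)=u(\xi_0\cdot x,\eta_0\cdot y)\,\chi(x/R,y/R),\qquad\hat\chi\in C_c^\infty ,$$
and let $R\to\infty$. Writing $P_{\sigma\tau}$ for the four quadrant projections, we get
$$\max_{\sigma,\tau}\|P_{\sigma\tau}u\|_1\le C\Big\|\sum_{\sigma,\tau}\theta(\sigma\xi_0,\tau\eta_0)P_{\sigma\tau}u\Big\|_1 . \tag{6.1}$$
This extends to absolutely convergent series.

Suppose that $\sum c_{\sigma\tau}\theta(\sigma\xi_0,\tau\eta_0)=0$, with the $c_{\sigma\tau}$ not all zero. For $0<\varrho<1$, write
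$$k_\pm(s)=\sum_{l\ge1}\varrho^le^{\pm ils}=u_1(s)\pm iu_2(s).$$
Then $\|u_1\|_1\le C$ and $\|u_2\|_1\approx\ell:=\log\frac1{1-\varrho}$ as $\varrho\to1$. Take
$$u(s,t)=\sum_{\sigma,\tau}\sigma\tau\,c_{\sigma\tau}k_\sigma(s)k_\tau(t).$$
The left side of (6.1) is comparable to $\ell^2$. On the right, the coefficient of $u_2(s)u_2(t)$ vanishes, so the right side is $O(\ell)$. This contradiction proves (a).

Finally, suppose that $f$ and all the $T_jf$ are integrable. Choose measures $\mu_i$ of uniformly bounded mass whose Fourier transforms have compact support away from the axes and eventually equal $1$ on each compact set away from the axes. By approximation in $L^1$, (c) applies to $f*\mu_i$. Fatou's lemma then gives $\|f\|_{H^1}\le C\sum\|T_jf\|_1$. The converse is the boundedness of $T_j$ from $H^1$ to $L^1$. **Q.E.D.**

**Proof of Theorem 1.2.** Write $\zeta=(\zeta_1,\zeta_2)\in\mathbb R^n\times\mathbb R^m$, and set
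$$\Sigma=\{(\zeta,\eta)\in S^{n+m-1}\times S^{m-1}:\zeta_2=|\zeta_2|\eta\}.$$
Let $(\zeta,\eta)\in\Sigma$. If $\zeta_2\ne0$, the only other reflection in $\Sigma$ is $(-\zeta,-\eta)$. If $\zeta_2=0$, all four reflections lie in $\Sigma$. So (a$_1$) and (a$_2$) are exactly the hypothesis of Theorem 1.4 on $\mathbb R^{n+m}\times\mathbb R^m$.

Let $f\in\mathcal S_0$, and lift it to
$$f_R(x,y,z)=f(x,y+z)\,\chi(z/R),\qquad\hat\chi\in C_c^\infty(\mathbb R^m).$$
The spectrum of $f_R$ lies within $O(1/R)$ of the set $\{((\xi,\eta),\eta):(\xi,\eta)\in\operatorname{supp}\hat f\}$. For large $R$, its directions therefore lie in $\Sigma'$.

Let $\mu(\zeta,\eta)$ be a Hilbert-valued symbol that is smooth near this set. Taylor's formula gives
$$\mu(D)f_R=\chi(z/R)\,\big(\mu((D_x,D_y),D_y)f\big)(x,y+z)+O(R^{-1}),$$
where the error decays rapidly in $(x,y+z)$ and in $z/R$. Hence
$$R^{-m}\|\mu(D)f_R\|_p^p\to\|\chi\|_p^p\,\|\mu((D_x,D_y),D_y)f\|_p^p .$$
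Apply this to $\theta$ and to the symbol of the product square function. Theorem 1.4 then yields $\|f\|_{H^p_F}\le C\sum\|T_jf\|_p$. The reverse inequality transfers in the same way; it is also [HL, Corollary 1.12]. This proves (b). The equivalence of (c) and (d), and the statement about $L^1$ functions, follow as before.

Conversely, assume (c). Test with $u(\xi_0\cdot x,\kappa\eta_0\cdot y)\chi(x/R,y/R)$, letting first $R\to\infty$ and then $\kappa\to0$. This gives (6.1) for the vectors $\theta((\sigma\xi_0,0),\tau\eta_0)$, and (a$_2$) follows.

Testing with $u(\xi_0\cdot x+\eta_0\cdot y)\chi(x/R,y/R)$ gives the one-variable analogue of (6.1) for the two vectors in (a$_1$). If they satisfied a linear relation with coefficients $c_\pm$, then $u=c_+k_+-c_-k_-$ would make the left side comparable to $\ell$ while the right side stayed bounded. This proves (a$_1$). **Q.E.D.**

## References

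[CF1] S.-Y. A. Chang and R. Fefferman, A continuous version of duality of $H^1$ with $BMO$ on the bidisc, Ann. of Math. 112 (1980), 179–201.

[CF2] S.-Y. A. Chang and R. Fefferman, The Calderón–Zygmund decomposition on product domains, Amer. J. Math. 104 (1982), 455–468.

[CG] M. Christ and D. Geller, Singular integral characterizations of Hardy spaces on homogeneous groups, Duke Math. J. 51 (1984), 547–598.

[CFLY] M. Cowling, Z. Fan, J. Li and L. Yan, Characterizations of product Hardy spaces on stratified groups by singular integrals and maximal functions, in *The Mathematical Heritage of Guido Weiss*, Birkhäuser.

[DR] G. De Philippis and F. Rindler, On the structure of $\mathcal A$-free measures and applications, Ann. of Math. 184 (2016), 1017–1039.

[FS] C. Fefferman and E. M. Stein, $H^p$ spaces of several variables, Acta Math. 129 (1972), 137–193.

[FLM] B. Foster, K. Li and H. Martikainen, Flag multiresolutions: T1, paraproducts and commutators, arXiv:2609.38092.

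[G] D. Goldberg, A local version of real Hardy spaces, Duke Math. J. 46 (1979), 27–42.

[GS] R. Gundy and E. M. Stein, $H^p$ theory for the poly-disc, Proc. Nat. Acad. Sci. USA 76 (1979), 1026–1029.

[HL] Y. Han and G. Lu, Discrete Littlewood–Paley–Stein theory and multi-parameter Hardy spaces associated with flag singular integrals, arXiv preprint, January 2008.

[HLLW] Y. Han, M.-Y. Lee, J. Li and B. D. Wick, Maximal functions, Littlewood–Paley theory, Riesz transforms and atomic decomposition in the multi-parameter flag setting, Mem. Amer. Math. Soc. 279 (2022).

[HLWW] Y. Han, J. Li, B. D. Wick and L. Wu, Chang–Wilson–Wolff and Hoeffding inequalities for flag square functions, arXiv:2611.39778.

[J] S. Janson, Characterizations of $H^1$ by singular integral transforms on martingales and $\mathbb R^n$, Math. Scand. 41 (1977), 140–152.

[JT] B. Jawerth and A. Torchinsky, A note on real interpolation of Hardy spaces in the polydisk, Proc. Amer. Math. Soc. 96 (1986), 227–232.

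[MRS] D. Müller, F. Ricci and E. M. Stein, Marcinkiewicz multipliers and multi-parameter structure on Heisenberg (-type) groups, I, Invent. Math. 119 (1995), 199–233.

[NRS] A. Nagel, F. Ricci and E. M. Stein, Singular integrals with flag kernels and analysis on quadratic CR manifolds, J. Funct. Anal. 181 (2001), 29–118.

[Sn] I. Ya. Šneĭberg, Spectral properties of linear operators in interpolation families of Banach spaces, Mat. Issled. 9 (1974), 214–229.

[S] E. M. Stein, *Harmonic Analysis: Real-Variable Methods, Orthogonality, and Oscillatory Integrals*, Princeton University Press, 1993.

[SW] E. M. Stein and G. Weiss, On the theory of harmonic functions of several variables, I, Acta Math. 103 (1960), 25–62.

[U1] A. Uchiyama, A constructive proof of the Fefferman–Stein decomposition of $BMO(\mathbb R^n)$, Acta Math. 148 (1982), 215–241.

[U2] A. Uchiyama, The Fefferman–Stein decomposition of smooth functions and its application to $H^p(\mathbb R^n)$, Pacific J. Math. 115 (1984), 217–255.
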